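\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Open Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}_n}
\newcommand{\Sp}{\mathbb{S}_n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ig}{\widetilde{\nabla}}

\begin{document}

\title[Toeplitz truncations and interpolation on the ball]{Toeplitz truncations and interpolation with $H^\infty$ on the unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Jones's real interpolation theorem for Hardy spaces from the disk to the unit ball of $\mathbb{C}^n$. For every $p\in(0,\infty)$, the couple $(H^p,H^\infty)$ is $K$-closed in $(L^p,L^\infty)$, and so $(H^p,H^\infty)_{\theta,r}=H^r$ when $1/r=(1-\theta)/p$. The same holds for Bergman spaces with B\'ekoll\`e-Bonami weights. The corresponding identity for the complex method is false when $n\geq2$. We obtain the bounded part of a function by applying a Toeplitz operator whose symbol vanishes where the function is large. The argument also gives $L^\infty$ truncations of vector fields under any differential constraint of constant rank.
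\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

For $p\in(0,\infty)$, the Hardy space $H^p$ of the unit ball $\B\subseteq\mathbb{C}^n$ consists of the holomorphic functions $f$ on $\B$ with
$$
    \|f\|_{H^p}^p:=\sup_{0<r<1}\int_{\Sp}|f(r\zeta)|^p\,d\nu(\zeta)<\infty,
$$
where $\nu$ is normalized surface measure on $\Sp:=\partial\B$. We write $H^\infty$ for the bounded holomorphic functions. Radial limits identify each $H^p$ with a closed subspace of $L^p(\nu)$.

A function in $L^p(\nu)$ splits into a bounded part and a small part when it is cut at a given height. This operation destroys holomorphy, and the basic problem in the interpolation of Hardy spaces is to find a substitute for it. For a couple of quasi-Banach spaces, put
$$
    K(t,f;\mathcal{X}_0,\mathcal{X}_1):=\inf\{\|f_0\|_{\mathcal{X}_0}+t\|f_1\|_{\mathcal{X}_1}:f=f_0+f_1\}.
$$
Following Pisier \cite{P1992}, a couple of subspaces $(\mathcal{Y}_0,\mathcal{Y}_1)$ is called $K$-closed in $(\mathcal{X}_0,\mathcal{X}_1)$ if the two $K$-functionals are comparable on $\mathcal{Y}_0+\mathcal{Y}_1$, uniformly in $t>0$. We denote the real and complex interpolation spaces by $(\cdot,\cdot)_{\theta,q}$ and $[\cdot,\cdot]_\theta$, see \cite{BL1976}. In one variable, the problem was solved by Jones \cite{J1983} in 1983.

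\begin{thmA}
Let $n=1$, $p\in[1,\infty)$, $\theta\in(0,1)$, and $\frac1r=\frac{1-\theta}{p}$. Then $(H^p,H^\infty)$ is $K$-closed in $(L^p,L^\infty)$, and
$$
    (H^p,H^\infty)_{\theta,r}=[H^p,H^\infty]_\theta=H^r.
$$
\end{thmA}

In several variables, the Szeg\H{o} projection handles exponents strictly between $1$ and $\infty$. Bourgain \cite{B1992} reached the lower endpoint by combining it with the Calder\'on-Zygmund decomposition.

\begin{thmB}
Let $n\geq1$ and $1\leq p<q<\infty$. Then $(H^p,H^q)$ is $K$-closed in $(L^p,L^q)$.
\end{thmB}

The upper endpoint is harder. Kislyakov and Xu \cite{KX1997} proved $K$-closedness up to $H^\infty$ on the bidisk, where one-variable multipliers are still available. On the ball, there are interpolation theorems in which $H^\infty$ is replaced by BMOA or the Bloch space, see \cite{Z2005}. To our knowledge, it has remained open whether Theorem B holds for $q=\infty$ in any dimension $n\geq2$. We refer to \cite{K1999} for a survey of the subject.

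The usual proofs of Theorem A do not transfer to the ball. Those in \cite{B1984,P1992} depend on outer functions and factorization. Jones's proof cuts $f$ off smoothly and then restores holomorphy with a bounded solution of a $\overline\partial$ equation with Carleson measure data. For $n\geq2$, such equations have solutions in BMO \cite{V1977}, but need not have bounded ones \cite{Be1987}.

The same question can be asked for weighted Bergman spaces. Write $z\overline w:=\sum_jz_j\overline w_j$, let $V$ be normalized volume on $\B$, and define the Carleson tents
$$
    \T(\zeta,t):=\{w\in\overline{\B}:|1-w\overline\zeta|<t\},\qquad\zeta\in\Sp,\quad t>0.
$$
For $s\in(1,\infty)$, a weight $\sigma$ on $\B$ belongs to the B\'ekoll\`e-Bonami class $B_s$ if
$$
    [\sigma]_{B_s}:=\sup_{\T}\,\langle\sigma\rangle_{\T}\langle\sigma^{1-s'}\rangle_{\T}^{s-1}<\infty,
$$
where the supremum is over all tents and $\langle\cdot\rangle_\T$ is the average with respect to $V$. The holomorphic functions in $L^p_\sigma:=L^p(\sigma\,dV)$ form the space $\A^p_\sigma$.

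Our approach resembles an idea of Stockdale and Wagner \cite{SW2021}. In their estimate for a Toeplitz operator $T_u$, each tent $\T$ carries the factor $\|u\|_{L^\infty(\T)}$. Thus, if the symbol $u$ is small on the tents where a weight is bad, then $T_u$ is bounded on a weighted space on which the Bergman projection need not be. They fix the symbol and adapt the weights to it. We fix a function $f$ and adapt the symbol to it, so that $T_uf$ is close to $f$ and lies in $L^\infty$, another space on which the projection is unbounded. This leads to the following results:
\begin{enumerate}
\addtolength{\itemsep}{0.2cm}
    \item the couple $(H^p,H^\infty)$ is $K$-closed for all $n\geq1$ and all $p\in(0,\infty)$,
    \item so is $(\A^p_\sigma,H^\infty)$ for every B\'ekoll\`e-Bonami weight $\sigma$, and
    \item the complex part of Theorem A fails for all $n\geq2$.
\end{enumerate}
Precise statements follow in Subsection \ref{MainResults}. Subsection \ref{Extensions} contains a Euclidean version and some questions.

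\subsection{Main Results}\label{MainResults}
Our principal result is a holomorphic substitute for cutting at height $\lambda$.

\begin{thm}\label{Hardy}
Let $n\geq1$ and $p\in(0,\infty)$. There exists $C=C(n,p)$ such that for all $f\in H^p$ and $\lambda>0$, there is $g\in H^\infty$ with
$$
    \|g\|_{H^\infty}\leq C\lambda\qquad\text{and}\qquad\int_{\Sp}|f-g|^p\,d\nu\leq C\int_{\{|f|>\lambda\}}|f|^p\,d\nu.
$$
\end{thm}

The Bergman space version needs no reverse H\"older or oscillation condition on the weight, and no relation between $p$ and $s$.

\begin{thm}\label{Bergman}
Let $n\geq1$, $p\in(0,\infty)$, $s\in(1,\infty)$, and $\sigma\in B_s$. There exists $C=C(n,p,s,[\sigma]_{B_s})$ such that for all $f\in\A^p_\sigma$ and $\lambda>0$, there is $g\in H^\infty$ with
$$
    \|g\|_{H^\infty}\leq C\lambda\qquad\text{and}\qquad\int_{\B}|f-g|^p\sigma\,dV\leq C\int_{\{|f|>\lambda\}}|f|^p\sigma\,dV.
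$$
\end{thm}

In the next two statements, either $X^p=H^p$ and $\omega=\nu$, or $X^p=\A^p_\sigma$ and $d\omega=\sigma\,dV$ with $\sigma\in\bigcup_{s>1}B_s$. We write $f^*$ for the decreasing rearrangement of $|f|$ with respect to $\omega$.

\begin{cor}\label{RealInterpolation}
Let $p\in(0,\infty)$. Then $(X^p,H^\infty)$ is $K$-closed in $(L^p(\omega),L^\infty(\omega))$, and
$$
    K(t,f;X^p,H^\infty)\approx\Big(\int_0^{t^p}f^*(x)^p\,dx\Big)^{1/p}
$$
for $f\in X^p$ and $t>0$. If $\theta\in(0,1)$, $q\in(0,\infty]$, and $\frac1r=\frac{1-\theta}{p}$, then
$$
    (X^p,H^\infty)_{\theta,q}=X^p\cap L^{r,q}(\omega).
$$
In particular, $(X^p,H^\infty)_{\theta,r}=X^r$.
\end{cor}

In \cite{SW2021}, interpolation is used to carry compactness between Bergman spaces with finite exponents. We can now start from $H^\infty$.

\begin{cor}\label{Compactness}
Let $0<p<r<\infty$ and let $T$ be a linear operator that is bounded on $X^p$ and on $H^\infty$. Then $T$ is bounded on $X^r$. If $T$ is also compact on $H^\infty$, then $T$ is compact on $X^r$.
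\end{cor}

The complex method behaves differently. The proof of the next result is elementary and may be known to specialists. We include it to complete the comparison with Theorem A.

\begin{thm}\label{ComplexInterpolation}
Let $p\in[1,\infty)$, $\theta\in(0,1)$, and $\frac1r=\frac{1-\theta}{p}$. Then $[H^p,H^\infty]_\theta\subsetneq H^r$ for all $n\geq2$. For the unweighted Bergman spaces, $[\A^p,H^\infty]_\theta\subsetneq\A^r$ for all $n\geq1$.
\end{thm}

Theorems \ref{Hardy} and \ref{Bergman} come from one pointwise estimate. Let $M\geq n+1$ be an integer. By a potential of order $M$ we mean a function
$$
    \Psi(z)=\int_{\B}\frac{d\mu(a)}{|1-z\overline a|^M},\qquad z\in\overline{\B},
$$
where $\mu$ is a finite positive Borel measure on $\B$. It is smooth in $\B$ and may be infinite on $\Sp$. Put $N:=M+1$ and let $dV_N:=c_N(1-|w|^2)^{N-n-1}\,dV$ have total mass one. We use the Toeplitz operators of this measure,
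$$
    T_uf(z):=\int_{\B}\frac{u(w)f(w)}{(1-z\overline w)^N}\,dV_N(w).
$$
The function $T_uf$ is holomorphic on $\B$ whenever $uf$ is bounded.

\begin{thm}\label{Truncation}
Let $\Psi$ be a potential of order $M$ and let $u:=(1-\Psi)_+^2$. If $f$ is holomorphic on $\B$ and $|f|\leq\lambda$ on $\{z\in\B:\Psi(z)<1\}$, then
\begin{equation}\label{MainEstimate}
    |T_uf-uf|\leq C\lambda\min(1,\Psi)
\end{equation}
on $\B$. Consequently,
\begin{equation}\label{MainConsequence}
    |T_uf|\leq C\lambda\qquad\text{and}\qquad|f-T_uf|\leq|f|\chi_{\{|f|>\lambda\}}+C\lambda\min(1,\Psi).
\end{equation}
The constants depend only on $n$ and $M$.
\end{thm}

The plan of cutting off and then correcting is Jones's. The new point is the choice of cutoff. For our symbol, the ordinary weighted solution of the $\overline\partial$ equation with data $f\overline\partial u$ is already bounded. Indeed, its value at $z$ involves only the scales at which a tent around $z$ meets $\{u\neq0\}$, and these scales contribute a bounded amount to $\Psi$. Two devices in the proof are borrowed from potential theory: the smooth truncation of potentials, due to Maz'ya and Adams, and the nearest point argument behind the boundedness principle. See \cite[Chapters 2 and 3]{AH1996} for both.

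\subsection{Extensions and Open Problems}\label{Extensions}
A similar symbol works for constraints other than holomorphy. Let $\mathcal{L}=\sum_{|\alpha|=l}L_\alpha\partial^\alpha$ act on functions $v:\R^n\to\R^m$, where the $L_\alpha$ are constant real matrices. One says that $\mathcal{L}$ has constant rank if the rank of $L(\xi):=\sum_{|\alpha|=l}L_\alpha\xi^\alpha$ is the same for all $\xi\in\R^n\setminus\{0\}$.

\begin{thm}\label{ConstantRank}
Let $\mathcal{L}$ have constant rank and $p\in[1,\infty)$. There exists $C=C(\mathcal{L},p)$ such that for all $v\in L^p(\R^n;\R^m)$ with $\mathcal{L}v=0$ in the sense of distributions and all $\lambda>0$, there is $g$ with
$$
    \mathcal{L}g=0,\qquad\|g\|_{L^\infty}\leq C\lambda,\qquad\text{and}\qquad\int_{\R^n}|v-g|^p\,dx\leq C\int_{\{|v|>\lambda\}}|v|^p\,dx.
$$
\end{thm}

Such truncations are used in the calculus of variations. They are known for gradients \cite{Zh1992}, closed differential forms \cite{S2022}, and symmetric divergence-free fields in $\R^3$ \cite{BGS2023}. We know of no earlier result for general operators of constant rank. Those constructions also leave $v$ unchanged outside a small set, which we do not claim.

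The following questions are left open here.

\begin{question}\label{Polydisk}
Is $(H^1,H^\infty)$ $K$-closed in $(L^1,L^\infty)$ on the polydisk of dimension at least three?
\end{question}

\begin{question}\label{Domains}
For which pseudoconvex domains does Theorem \ref{Hardy} hold?
\end{question}

\begin{question}
Describe $[H^1,H^\infty]_\theta$ on $\B$ for $n\geq2$.
\end{question}

Open Question \ref{Polydisk} is the case not covered by \cite{KX1997}, and our one-parameter argument does not reach it. For Open Question \ref{Domains}, we expect the method to apply to smooth strongly pseudoconvex domains, but we have not carried this out.

Section \ref{Preliminaries} collects the geometry we need and constructs the potentials. We prove Theorem \ref{Truncation} in Section \ref{TruncationSection}. Section \ref{InterpolationSection} contains the proofs of Theorems \ref{Hardy} and \ref{Bergman}, their corollaries, and Theorem \ref{ComplexInterpolation}. Theorem \ref{ConstantRank} is proved in Section \ref{EuclideanSection}.

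\section{Preliminaries}\label{Preliminaries}

The notation $A\lesssim B$ means $A\leq CB$, where $C$ depends only on the parameters allowed in the statement being proved. We use $A\approx B$ for a two-sided estimate.

\subsection{Geometry of the unit ball}
The standard facts in this subsection can be found in \cite[Sections 2.2 and 5.1]{R1980}. For $z,w\in\overline{\B}$, set
$$
    d(z,w):=|1-z\overline w|\qquad\text{and}\qquad\delta(z):=1-|z|^2.
$$
The function $\sqrt d$ satisfies the triangle inequality on $\overline{\B}$, and we have
\begin{equation}\label{Triangle}
    d(z,a)\leq2d(z,w)+2d(w,a),\qquad\delta(z)\leq2d(z,w),\qquad|z-w|^2\leq2d(z,w).
\end{equation}
Let $\phi_a$ be the involutive automorphism of $\B$ with $\phi_a(0)=a$. It preserves the measure $d\tau:=\delta^{-n-1}\,dV$ and satisfies
\begin{equation}\label{Mobius}
    1-\phi_a(z)\overline{\phi_a(w)}=\frac{\delta(a)(1-z\overline w)}{(1-z\overline a)(1-a\overline w)}.
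\end{equation}
In particular,
\begin{equation}\label{MobiusSpecial}
    \delta(\phi_a(w))=\frac{\delta(a)\delta(w)}{d(a,w)^2}\qquad\text{and}\qquad1-a\overline{\phi_a(w)}=\frac{\delta(a)}{1-a\overline w}.
\end{equation}
Put $D_z:=\{w\in\B:|\phi_z(w)|<\frac12\}$. By \eqref{Triangle} and \eqref{MobiusSpecial},
\begin{equation}\label{Local}
    d(z,w)\leq\tfrac83\min(\delta(z),\delta(w))\quad\text{and}\quad\delta(w)\approx\delta(z)\qquad\text{for }w\in D_z.
\end{equation}

For a real $C^1$ function $u$ on $\B$, the invariant gradient is $\ig u(w):=\nabla(u\circ\phi_w)(0)$. Since $\phi_z\circ\phi_w$ and $\phi_{\phi_z(w)}$ differ by a unitary map, and the singular values of $\phi_w'(0)$ are at least $\delta(w)$,
\begin{equation}\label{Gradient}
    |\ig(u\circ\phi_z)|=|\ig u|\circ\phi_z\qquad\text{and}\qquad\delta|\nabla u|\leq|\ig u|.
\end{equation}

Finally, $\{w:d(z,w)\leq t\}$ has volume at most a constant times $t^{n+1}$, and $\delta\leq2t$ on this set. Hence
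\begin{equation}\label{Volume}
    \int_{\{w:\,d(z,w)\leq t\}}\delta(w)^b\,d\tau(w)\lesssim t^b\qquad\text{for }z\in\B,\ t>0,\ b\geq n+1.
\end{equation}

\subsection{Tents and weights}
We have $V(\T(\zeta,t))\approx\min(1,t)^{n+1}$ and $\nu(\T(\zeta,t))\approx\min(1,t)^n$. If $\sigma\in B_s$, then H\"older's inequality gives
\begin{equation}\label{BsHolder}
    \langle b\rangle_\T^s\int_\T\sigma\,dV\leq[\sigma]_{B_s}\int_\T b^s\sigma\,dV
\end{equation}
for every tent $\T$ and every $b\geq0$. Take $b$ to be the indicator of a smaller tent. We find that $\omega=\sigma\,dV$ satisfies
\begin{equation}\label{Doubling}
    \omega(\T(\zeta,Rt))\leq C_\omega R^{\beta}\omega(\T(\zeta,t))\qquad\text{for }\zeta\in\Sp,\ t>0,\ R\geq1,
\end{equation}
with $\beta=(n+1)s$. The measure $\omega=\nu$ satisfies \eqref{Doubling} with $\beta=n$.

For $z\in\B$, choose $z'\in\Sp$ with $z=|z|z'$ and put
$$
    \T_z:=\T(z',8\delta(z)).
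$$
Since $d(z,z')\leq\delta(z)$, it follows from \eqref{Triangle} and \eqref{Local} that $D_z\subseteq\T_z$.

\subsection{Potentials}
The invariant gradient of a potential has an extra decaying factor in its kernel.

\begin{lemma}\label{PotentialGradient}
If $\Psi$ is the potential of order $M$ of a measure $\mu$, then for $w\in\B$,
$$
    |\ig\Psi(w)|\lesssim\int_{\B}\frac{\delta(w)^{1/2}}{d(w,a)^{M+1/2}}\,d\mu(a)\lesssim\Psi(w).
$$
\end{lemma}

\begin{proof}
Fix $a\in\B$ and put $b=\phi_w(a)$, so that $a=\phi_w(b)$. By \eqref{Mobius},
$$
    \log d(\phi_w(\xi),a)=\log d(w,a)+\log|1-\xi\overline b|-\log|1-\xi\overline w|.
$$
The gradient of this function at $\xi=0$ has length $|w-b|$. By \eqref{Triangle} and \eqref{MobiusSpecial},
$$
    |w-b|^2\leq2d(w,b)=\frac{2\delta(w)}{d(w,a)}.
$$
Differentiating under the integral gives the first inequality. The second follows from $\delta(w)\leq2d(w,a)$.
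\end{proof}

Next, we construct a small potential that is at least one on a given set. It is a version of the Marcinkiewicz integral.

\begin{lemma}\label{PotentialConstruction}
Let $p\in(0,\infty)$ and let $\omega$ be a finite measure on $\overline{\B}$ satisfying \eqref{Doubling}. Let $M\geq n+1$ be an integer with $M\min(1,p)>\beta$. For every $E\subseteq\B$, there exist at most countably many points $a_j\in E$ with pairwise disjoint tents $\T_{a_j}$, and a potential $\Psi$ of order $M$, such that
$$
    \Psi\geq1\ \text{ on }E\qquad\text{and}\qquad\int\min(1,\Psi)^p\,d\omega\lesssim\sum_j\omega(\T_{a_j}).
$$
The constant depends only on $p$, $M$, $\beta$, and $C_\omega$.
\end{lemma}

\begin{proof}
For $k=0,1,2,\ldots$ in turn, select a maximal family of points of $E\cap\{2^{-k-1}<\delta\leq2^{-k}\}$ whose tents are disjoint from each other and from those already selected. Each family is finite by volume considerations. Call the selected points $a_j$. By disjointness, $\sum_j\delta(a_j)^{n+1}\lesssim1$, so
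$$
    \Psi(z):=\sum_j\Big(\frac{100\,\delta(a_j)}{d(z,a_j)}\Big)^M
$$
is a potential of order $M$.

Let $z\in E$. By maximality, there exist $j$ with $\delta(z)\leq2\delta(a_j)$ and a point $w\in\T_z\cap\T_{a_j}$. The triangle inequality along $z,z',w,a_j',a_j$ gives
$$
    d(z,a_j)^{1/2}\leq(\sqrt2+4+\sqrt8+1)\,\delta(a_j)^{1/2}\leq10\,\delta(a_j)^{1/2}.
$$
Thus $\Psi(z)\geq1$.

Put $\gamma=M\min(1,p)$. Then
$$
    \min(1,\Psi(w))^p\leq\Psi(w)^{\min(1,p)}\lesssim\sum_j\Big(\frac{\delta(a_j)}{d(w,a_j)}\Big)^\gamma.
$$
By \eqref{Triangle}, $\delta(a)+d(w,a')\lesssim d(w,a)$. Since $\gamma>\beta$, we obtain from \eqref{Doubling} that
$$
    \int\Big(\frac{\delta(a)}{d(w,a)}\Big)^\gamma d\omega(w)\lesssim\sum_{k\geq0}2^{-k\gamma}\omega\big(\T(a',2^{k+3}\delta(a))\big)\lesssim\omega(\T_a).
$$
Summing over $a=a_j$ finishes the proof.
\end{proof}

\section{Toeplitz truncations}\label{TruncationSection}

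Throughout this section, $M\geq n+1$ is an integer and $N=M+1$.

\subsection{Two integral estimates}
The first estimate is a form of Charpentier's formula for the minimal solution of the $\overline\partial$ equation \cite{C1980}. We give a direct proof.

\begin{lemma}\label{Formula}
Let $u\in C^1(\B)$ be real, let $f$ be holomorphic on $\B$, and suppose that $uf$ is bounded. Then for $z\in\B$,
$$
    |T_uf(z)-u(z)f(z)|\lesssim\int_{\B}|f(w)||\ig u(w)|\Big(\frac{\delta(w)}{d(z,w)}\Big)^N\frac{d\tau(w)}{|\phi_z(w)|^{2n-1}}.
$$
\end{lemma}

\begin{proof}
Fix $z$. By \eqref{MobiusSpecial},
\begin{equation}\label{KernelChange}
    \frac{\delta(\phi_z(w))}{1-z\overline{\phi_z(w)}}=\frac{\delta(w)}{1-w\overline z}.
\end{equation}
Since $dV_N=c_N\delta^N\,d\tau$, the substitution $w\mapsto\phi_z(w)$ yields
$$
    T_uf(z)=\int_{\B}UF\,dV_N,\qquad\text{where}\quad U:=u\circ\phi_z\quad\text{and}\quad F(w):=\frac{f(\phi_z(w))}{(1-w\overline z)^N}.
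$$
Let $A(r):=\int_{\Sp}(UF)(r\zeta)\,d\nu(\zeta)$. Then $A(0)=u(z)f(z)$ and $T_uf(z)=\int A(|w|)\,dV_N(w)$, so
$$
    |T_uf(z)-u(z)f(z)|\leq\int_0^1|A'(r)|\,V_N(\{|w|>r\})\,dr\lesssim\int_0^1|A'(r)|(1-r^2)^{N-n}\,dr.
$$

Write $\mathcal{R}=\sum_jw_j\partial/\partial w_j$ and $\overline{\mathcal{R}}=\sum_j\overline w_j\partial/\partial\overline w_j$. The quantity $rA'(r)$ is the mean of $(\mathcal{R}+\overline{\mathcal{R}})(UF)$ over the sphere of radius $r$. The mean of $(\mathcal{R}-\overline{\mathcal{R}})(UF)$ is zero, because $\nu$ is invariant under $\zeta\mapsto e^{i\vartheta}\zeta$. As $F$ is holomorphic, we get
$$
    rA'(r)=2\int_{\Sp}(F\,\overline{\mathcal{R}}U)(r\zeta)\,d\nu(\zeta).
$$
By \eqref{Gradient}, $2|\overline{\mathcal{R}}U(w)|\leq|w||\ig U(w)|/\delta(w)$. Using $dV=2nr^{2n-1}\,dr\,d\nu$, we arrive at
$$
    |T_uf(z)-u(z)f(z)|\lesssim\int_{\B}|f(\phi_z(w))||\ig u(\phi_z(w))|\Big(\frac{\delta(w)}{d(z,w)}\Big)^N\frac{d\tau(w)}{|w|^{2n-1}}.
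$$
Substitute $w\mapsto\phi_z(w)$ once more. By \eqref{KernelChange}, this leaves $\delta(w)/d(z,w)$ unchanged.
\end{proof}

The second estimate shows that the kernel of Lemma \ref{Formula}, applied to the kernel of Lemma \ref{PotentialGradient}, returns the kernel of the potential with no loss in the exponent $M$.

\begin{lemma}\label{Convolution}
For all $z,a\in\B$ and $\rho>0$,
$$
    \int_{\{w:\,d(z,w)\geq\rho\}}\Big(\frac{\delta(w)}{d(z,w)}\Big)^N\frac{\delta(w)^{1/2}}{d(w,a)^{M+1/2}}\,d\tau(w)\lesssim\frac{1}{(\rho+d(z,a))^M}.
$$
\end{lemma}

\begin{proof}
Put $\ell=\rho+d(z,a)$. On the domain of integration, \eqref{Triangle} gives
$$
    \max(d(z,w),d(w,a))\geq\ell/5.
$$
For $t\in2^{\mathbb{Z}}$, consider the part of the domain where $t/2<\min(d(z,w),d(w,a))\leq t$. There, the larger of the two distances is at least a constant times $\ell+t$.

We apply \eqref{Volume} with $b=N+\frac12$. The points with $d(z,w)\leq d(w,a)$ contribute at most a constant times
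$$
    \frac{t^{N+1/2}}{t^N(\ell+t)^{M+1/2}}=\frac{t^{1/2}}{(\ell+t)^{M+1/2}}.
$$
The points with $d(w,a)<d(z,w)$ contribute at most a constant times
$$
    \frac{t^{N+1/2}}{(\ell+t)^Nt^{M+1/2}}=\frac{t}{(\ell+t)^{M+1}}.
$$
The sum of each expression over $t\in2^{\mathbb{Z}}$ is at most a constant times $\ell^{-M}$.
\end{proof}

\subsection{The pointwise bound}

\begin{proof}[Proof of Theorem \ref{Truncation}]
Let $G:=\{w\in\B:\Psi(w)<1\}$. If $G$ is empty, then $u=0$ and \eqref{MainEstimate} is trivial, so assume otherwise. The symbol $u$ is $C^1$ on $\B$, and
$$
    |uf|\leq\lambda,\qquad|f||\ig u|\leq2\lambda\chi_G|\ig\Psi|.
$$
Fix $z\in\B$. We split the integral of Lemma \ref{Formula} as $I_1+I_2$, where $I_1$ is taken over $G\cap D_z$ and $I_2$ over $G\setminus D_z$.

Let $w\in G\cap D_z$. By \eqref{Triangle} and \eqref{Local}, $d(z,a)\lesssim\delta(w)+d(w,a)\lesssim d(w,a)$ for every $a$. Hence $\Psi(w)\lesssim\Psi(z)$. Also $\Psi(w)<1$, so Lemma \ref{PotentialGradient} gives $|\ig\Psi(w)|\lesssim\min(1,\Psi(z))$. Therefore
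$$
    I_1\lesssim\lambda\min(1,\Psi(z))\int_{\{|\xi|<1/2\}}\frac{d\tau(\xi)}{|\xi|^{2n-1}}\lesssim\lambda\min(1,\Psi(z)).
$$

To estimate $I_2$, put
$$
    \rho:=\inf_{w\in G}d(z,w),
$$
and note that $\rho\geq\delta(z)/2>0$. We have $|\phi_z|\geq\frac12$ outside $D_z$, and $G\subseteq\{w:d(z,w)\geq\rho\}$. Lemma \ref{PotentialGradient}, Tonelli's theorem, and Lemma \ref{Convolution} thus give
$$
    I_2\lesssim\lambda\int_{\B}\frac{d\mu(a)}{(\rho+d(z,a))^M}.
$$
The last integral is at most $\Psi(z)$. It is also bounded. To see this, choose $w_0\in G$ with $d(z,w_0)\leq2\rho$. Then $d(w_0,a)\leq4(\rho+d(z,a))$ for every $a$, and so
$$
    \int_{\B}\frac{d\mu(a)}{(\rho+d(z,a))^M}\leq4^M\Psi(w_0)\leq4^M.
$$
This proves \eqref{MainEstimate}.

The estimates \eqref{MainConsequence} follow from \eqref{MainEstimate}, since $|uf|\leq\lambda$ and $0\leq1-u\leq\min(1,2\Psi)$.
\end{proof}

\section{Interpolation with $H^\infty$}\label{InterpolationSection}

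\subsection{The real method}
For $b\in L^1(\nu)$, the invariant Poisson integral is
$$
    \mathcal{P}b(z):=\int_{\Sp}\frac{\delta(z)^n}{d(z,\zeta)^{2n}}\,b(\zeta)\,d\nu(\zeta).
$$
It satisfies $\mathcal{P}1=1$. We use the following classical facts, see \cite[Sections 5.2, 5.4, and 5.6]{R1980}. The second is Kor\'anyi's maximal theorem.

\begin{prop}\label{Classical}
Let $p\in(0,\infty)$.
\begin{enumerate}
    \item If $f\in H^p$, then $|f(z)|^p\leq\mathcal{P}(|f|^p)(z)$ for $z\in\B$. Moreover, $H^p\cap L^r(\nu)=H^r$ for $r>p$.
    \item If $\alpha>1$, $t>0$, and $0\leq b\in L^1(\nu)$, then
    $$
        \nu\Big(\Big\{\zeta\in\Sp:\sup_{z:\,d(z,\zeta)<\alpha\delta(z)}\mathcal{P}b(z)>t\Big\}\Big)\leq\frac{C(n,\alpha)}{t}\int_{\Sp}b\,d\nu.
    $$
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{Hardy}]
Put $\lambda_1=2^{1/p}\lambda$ and $E=\{z\in\B:|f(z)|>\lambda_1\}$. Let $a_j$ and $\Psi$ be given by Lemma \ref{PotentialConstruction} with $\omega=\nu$ and the smallest admissible $M$. Then $|f|\leq\lambda_1$ wherever $\Psi<1$. By Theorem \ref{Truncation}, the holomorphic function $g:=T_uf$ satisfies $|g|\lesssim\lambda$ and
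$$
    |f-g|\leq|f|\chi_{\{|f|>\lambda_1\}}+C\lambda\min(1,\Psi)\qquad\text{on }\B.
$$
For $\zeta\in\Sp$ and $r\in(0,1)$, we have $d(\zeta,a)\leq2d(r\zeta,a)$, and hence $\Psi(r\zeta)\leq2^M\Psi(\zeta)$. Since $\lambda_1>\lambda$, taking radial limits gives
$$
    |f-g|\leq|f|\chi_{\{|f|>\lambda\}}+C\lambda\min(1,\Psi)\qquad\text{almost everywhere on }\Sp.
$$
By Lemma \ref{PotentialConstruction},
\begin{equation}\label{HardyReduction}
    \int_{\Sp}|f-g|^p\,d\nu\lesssim\int_{\{|f|>\lambda\}}|f|^p\,d\nu+\lambda^p\sum_j\nu(\T_{a_j}).
\end{equation}

Let $b=|f|^p\chi_{\{|f|>\lambda\}}$ on $\Sp$. Part (1) of Proposition \ref{Classical} gives
$$
    2\lambda^p<|f(a_j)|^p\leq\lambda^p+\mathcal{P}b(a_j),
$$
so $\mathcal{P}b(a_j)>\lambda^p$. Every $\zeta\in\T_{a_j}\cap\Sp$ satisfies $d(a_j,\zeta)<18\delta(a_j)$ by \eqref{Triangle}. As the tents are disjoint, part (2) of Proposition \ref{Classical} yields
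$$
    \lambda^p\sum_j\nu(\T_{a_j})\lesssim\int_{\Sp}b\,d\nu.
$$
Together with \eqref{HardyReduction}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bergman}]
Put $\gamma=p/s$, $\lambda_1=2^{1/\gamma}\lambda$, and $E=\{|f|>\lambda_1\}$. Apply Lemma \ref{PotentialConstruction} with $\omega=\sigma\,dV$, and then Theorem \ref{Truncation}. As above, $g:=T_uf$ satisfies $|g|\lesssim\lambda$ and
\begin{equation}\label{BergmanReduction}
    \int_{\B}|f-g|^p\sigma\,dV\lesssim\int_{\{|f|>\lambda\}}|f|^p\sigma\,dV+\lambda^p\sum_j\int_{\T_{a_j}}\sigma\,dV.
\end{equation}

Let $b=|f|^\gamma\chi_{\{|f|>\lambda\}}$ and $a\in E$. Since $|f\circ\phi_a|^\gamma$ is subharmonic,
$$
    2\lambda^\gamma<|f(a)|^\gamma\leq\lambda^\gamma+4^n\int_{\{|\xi|<1/2\}}b\circ\phi_a\,dV\leq\lambda^\gamma+4^n\int_{D_a}b\,d\tau.
$$
By \eqref{Local} and the inclusion $D_a\subseteq\T_a$, this implies $\lambda^\gamma\lesssim\langle b\rangle_{\T_a}$. Now \eqref{BsHolder} gives
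$$
    \lambda^p\int_{\T_a}\sigma\,dV\lesssim\int_{\T_a\cap\{|f|>\lambda\}}|f|^p\sigma\,dV.
$$
Sum over the disjoint tents $\T_{a_j}$ and insert the result in \eqref{BergmanReduction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{RealInterpolation}]
The measure $\omega$ is finite, so $X^p+H^\infty=X^p$. Let $f\in X^p$ and write $f=f_0+f_1$ with $f_0\in L^p(\omega)$ and $f_1\in L^\infty(\omega)$. We claim that there is $g\in H^\infty$ with
$$
    \|f-g\|_{X^p}\lesssim\|f_0\|_{L^p(\omega)}\qquad\text{and}\qquad\|g\|_{H^\infty}\lesssim\|f_1\|_{L^\infty(\omega)}.
$$
If $f_1=0$, take $g=0$. Otherwise, apply Theorem \ref{Hardy} or Theorem \ref{Bergman} with $\lambda=2\|f_1\|_{L^\infty(\omega)}$, and note that $|f|\leq2|f_0|$ on $\{|f|>\lambda\}$. This proves the claim, and hence $K$-closedness.

By \cite[Theorems 5.2.1 and 5.3.1]{BL1976},
$$
    K(t,f;L^p,L^\infty)\approx\Big(\int_0^{t^p}f^*(x)^p\,dx\Big)^{1/p}\qquad\text{and}\qquad(L^p,L^\infty)_{\theta,q}=L^{r,q}.
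$$
The remaining assertions follow, since $X^p\cap L^r(\omega)=X^r$.
\end{proof}

For compactness, we use a theorem of Cobos and Persson \cite[Theorem 3.1]{CP1998}.

\begin{prop}\label{CobosPersson}
Let $(\mathcal{X}_0,\mathcal{X}_1)$ be a quasi-Banach couple and let $T$ be a linear operator that is bounded on both spaces and compact on one of them. Then $T$ is compact on $(\mathcal{X}_0,\mathcal{X}_1)_{\theta,q}$ for all $\theta\in(0,1)$ and $q\in(0,\infty]$.
\end{prop}

\begin{proof}[Proof of Corollary \ref{Compactness}]
By Corollary \ref{RealInterpolation}, $X^r=(X^p,H^\infty)_{\theta,r}$ with $\theta=1-p/r$. This gives boundedness, and Proposition \ref{CobosPersson} gives compactness.
\end{proof}

\subsection{The complex method}
The obstruction comes from lacunary series in one variable.

\begin{proof}[Proof of Theorem \ref{ComplexInterpolation}]
Let either $X^p=H^p$, $\omega=\nu$, and $\kappa=n-1\geq1$, or $X^p=\A^p$, $\omega=V$, and $\kappa=n$. In both cases, the image of $\omega$ under $z\mapsto z_1$ is $\kappa(1-|\xi|^2)^{\kappa-1}\,dA(\xi)$, where $A$ is normalized area on the disk $\mathbb{D}$.

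For $f\in X^p$, write $F(\xi):=f(\xi,0,\ldots,0)=\sum_jc_j(f)\xi^j$. The value $F(z_1)$ is the mean of $f(z_1,e^{i\vartheta}z_2,\ldots,e^{i\vartheta}z_n)$ over $\vartheta$. Applying Jensen's inequality to the dilates of $f$ and passing to the limit, we get
$$
    \kappa\int_{\mathbb{D}}|F(\xi)|^p(1-|\xi|^2)^{\kappa-1}\,dA(\xi)\leq\|f\|_{X^p}^p.
$$
The $L^p$ mean of $F$ on $\{|\xi|=t\}$ is at least $|c_j(f)|t^j$. Take $j=2^k$ on the annulus $1-2^{-k}\leq t<1-2^{-k-1}$, where $t^j\geq\frac14$ for $k\geq1$. This gives the first of the estimates
$$
    \sum_{k\geq1}2^{-k\kappa}|c_{2^k}(f)|^p\lesssim\|f\|_{X^p}^p,\qquad\sum_{k\geq1}|c_{2^k}(f)|^2\leq\|f\|_{H^\infty}^2,
$$
and the second follows from Parseval's identity. Interpolation with change of measure \cite[Theorem 5.5.3]{BL1976} now yields
\begin{equation}\label{Paley}
    \Big(\sum_{k\geq1}\big(2^{-k\kappa/r}|c_{2^k}(f)|\big)^q\Big)^{1/q}\lesssim\|f\|_{[X^p,H^\infty]_\theta},\qquad\frac1q=\frac1r+\frac\theta2.
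\end{equation}

Consider the polynomials $f_J(z):=\sum_{k=1}^J2^{k\kappa/r}z_1^{2^k}$. By \eqref{Paley},
$$
    \|f_J\|_{[X^p,H^\infty]_\theta}\gtrsim J^{1/r+\theta/2}.
$$
On the other hand, $|f_J(z)|\lesssim\min(2^J,(1-|z_1|)^{-1})^{\kappa/r}$, so
$$
    \|f_J\|_{X^r}^r\lesssim\int_0^1\min(2^J,x^{-1})^\kappa x^{\kappa-1}\,dx\lesssim J.
$$
The two norms are therefore not equivalent. The space $[X^p,H^\infty]_\theta$ embeds continuously in $X^r$, because $[L^p,L^\infty]_\theta=L^r$. By the open mapping theorem, the inclusion is strict.
\end{proof}

\section{Truncation under constraints of constant rank}\label{EuclideanSection}

In this section, a Littlewood-Paley sum takes the place of the Toeplitz operator.

Because the rank is constant, the Moore-Penrose inverse $L(\xi)^\dagger$ is smooth on $\R^n\setminus\{0\}$. Hence the orthogonal projection $\Pi(\xi)=I-L(\xi)^\dagger L(\xi)$ onto $\ker L(\xi)$ is smooth, even, and homogeneous of degree zero. Fix a real radial $\eta\in C^\infty(\R^n)$ with $\eta=1$ on $\{|\xi|\leq1\}$ and $\eta=0$ on $\{|\xi|\geq2\}$. For $k\in\mathbb{Z}$, let $S_k$ and $R_k$ be the Fourier multipliers with symbols
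$$
    \eta(2^{-k}\xi)\qquad\text{and}\qquad\big(\eta(2^{-k-1}\xi)-\eta(2^{-k+2}\xi)\big)\Pi(\xi),
$$
and put $\Delta_k=S_k-S_{k-1}$. The kernel of $R_k$ is $2^{kn}R(2^kx)$ for a fixed real matrix-valued Schwartz function $R$, and $\mathcal{L}R_k=0$. The symbol of $(I-R_k)\Delta_k$ is that of $\Delta_k$ times $L(\xi)^\dagger L(\xi)$. Therefore
\begin{equation}\label{Reproducing}
    R_k\Delta_kv=\Delta_kv\qquad\text{whenever }\mathcal{L}v=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ConstantRank}]
We first construct the symbol. Call a ball $B$ bad if $\langle|v|\rangle_B>2\lambda$. For such a ball, $\lambda^p|B|\leq\int_{B\cap\{|v|>\lambda\}}|v|^p\,dx$, so the radii of the bad balls are bounded. The Vitali covering lemma gives disjoint bad balls $B(x_j,t_j)$ such that every bad ball $B(x,t)$ meets some $B(x_j,t_j)$ with $t\leq2t_j$. Put $M=n+1$ and
$$
    \Psi(x,t):=\sum_j\Big(\frac{6t_j}{t_j+t+|x-x_j|}\Big)^M,\qquad x\in\R^n,\quad t\geq0.
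$$
This function is finite for $t>0$, decreases to $0$ as $t\to\infty$, and is at least $1$ when $B(x,t)$ is bad. Write $\psi:=\min(1,\Psi(\cdot,0))$. Then
\begin{equation}\label{EuclideanSize}
    \int_{\R^n}\psi^p\,dx\leq\int_{\R^n}\Psi(x,0)\,dx\lesssim\sum_jt_j^n\lesssim\lambda^{-p}\int_{\{|v|>\lambda\}}|v|^p\,dx.
\end{equation}
Define $u_k(x):=(1-\Psi(x,2^{-k}))_+$. As $k$ runs from $-\infty$ to $\infty$, $u_k$ decreases from $1$ to $1-\psi$. If $u_k(x)>0$, then no ball $B(x,t)$ with $t\geq2^{-k}$ is bad. The decay of the kernel of $S_k$ therefore gives
\begin{equation}\label{GoodBound}
    |S_kv(y)|+|S_{k-1}v(y)|\lesssim\lambda(1+2^k|x-y|)^{n+1}\qquad\text{for all }y,\text{ if }u_k(x)>0.
\end{equation}

Next, we prove the analogue of \eqref{MainEstimate}. By \eqref{Reproducing}, the error $e_k:=R_k(u_k\Delta_kv)-u_k\Delta_kv$ is given by
\begin{equation}\label{Commutator}
    e_k(x)=\int_{\R^n}2^{kn}R(2^k(x-y))\big(u_k(y)-u_k(x)\big)\Delta_kv(y)\,dy.
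\end{equation}
We claim that
\begin{equation}\label{ErrorSum}
    \sum_{k\in\mathbb{Z}}|e_k|\lesssim\lambda\psi.
\end{equation}
Set
$$
    \Theta_k(x):=\Psi(x,2^{-k})-\Psi(x,2^{-k+1})\approx\sum_j\frac{2^{-k}t_j^M}{(t_j+2^{-k}+|x-x_j|)^{M+1}},
$$
and let $\Theta_k^*:=\Theta_k\chi_{\{u_k>0\}}$. Telescoping gives $\sum_k\Theta_k^*\leq\psi$.

Suppose that $2^{i-1}\leq1+2^k|x-y|<2^i$ with $i\geq1$, and that $u_k(x)\neq u_k(y)$. Then $u_k(x)>0$ or $u_k(y)>0$. In either case, $|\Delta_kv(y)|\lesssim2^{i(n+1)}\lambda$ by \eqref{GoodBound}, and
$$
    \Psi(x,2^{i-k})\leq\Psi(x,2^{-k}+|x-y|)\leq\min\big(\Psi(x,2^{-k}),\Psi(y,2^{-k})\big)<1.
$$
Thus $u_{k-i}(x)>0$. On the segment from $x$ to $y$, each denominator $t_j+2^{-k}+|\cdot-x_j|$ is at least $2^{-i}$ times its value at $x$. By the mean value theorem and the formula for $\Theta_k$,
$$
    |u_k(x)-u_k(y)|\lesssim2^{i(M+2)}\Theta_k(x)\lesssim2^{i(2M+2)}\Theta_{k-i}^*(x).
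$$
Insert these bounds in \eqref{Commutator}. Since $R$ decays faster than any power,
$$
    |e_k(x)|\lesssim\lambda\sum_{i\geq1}2^{-i}\Theta_{k-i}^*(x).
$$
Summing in $k$ proves \eqref{ErrorSum}.

Finally, let $g_J:=\sum_{k=-J}^JR_k(u_k\Delta_kv)$, so that $\mathcal{L}g_J=0$. Summation by parts gives
$$
    g_J=u_JS_Jv-u_{-J}S_{-J-1}v+\sum_{k=-J}^{J-1}(u_k-u_{k+1})S_kv+\sum_{k=-J}^Je_k.
$$
The differences $u_k-u_{k+1}$ are nonnegative, have sum $\psi$, and vanish where $u_k=0$. Hence \eqref{GoodBound} and \eqref{ErrorSum} show that $|g_J|\lesssim\lambda$, and that the last two sums converge absolutely as $J\to\infty$ with limits bounded by $C\lambda\psi$. Also, $S_Jv\to v$ almost everywhere, and $S_{-J-1}v\to0$ uniformly by H\"older's inequality. Thus $g_J$ converges boundedly almost everywhere to a function $g$ with
$$
    \mathcal{L}g=0,\qquad|g|\lesssim\lambda,\qquad\text{and}\qquad|g-(1-\psi)v|\lesssim\lambda\psi.
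$$
It follows that $|v-g|\leq|v|\chi_{\{|v|>\lambda\}}+C\lambda\psi$, and \eqref{EuclideanSize} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH1996} D. R. Adams and L. I. Hedberg, \emph{Function spaces and potential theory}, Springer, Berlin, 1996.

\bibitem{BGS2023} L. Behn, F. Gmeineder, and S. Schiffer, \emph{On symmetric div-quasiconvex hulls and divsym-free $L^\infty$-truncations}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{40} (2023).

\bibitem{BL1976} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces. An introduction}, Springer, Berlin, 1976.

\bibitem{Be1987} B. Berndtsson, \emph{$\overline\partial_b$ and Carleson type inequalities}, Complex analysis II, Lecture Notes in Math. \textbf{1276}, Springer, Berlin, 1987.

\bibitem{B1984} J. Bourgain, \emph{New Banach space properties of the disc algebra and $H^\infty$}, Acta Math. \textbf{152} (1984), 1--48.

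\bibitem{B1992} J. Bourgain, \emph{Some consequences of Pisier's approach to interpolation}, Israel J. Math. \textbf{77} (1992), 165--185.

\bibitem{C1980} P. Charpentier, \emph{Formules explicites pour les solutions minimales de l'\'equation $\overline\partial u=f$ dans la boule et dans le polydisque de $\mathbb{C}^n$}, Ann. Inst. Fourier \textbf{30} (1980), 121--154.

\bibitem{CP1998} F. Cobos and L.-E. Persson, \emph{Real interpolation of compact operators between quasi-Banach spaces}, Math. Scand. \textbf{82} (1998), 138--160.

\bibitem{J1983} P. W. Jones, \emph{$L^\infty$ estimates for the $\overline\partial$ problem in a half-plane}, Acta Math. \textbf{150} (1983), 137--152.

\bibitem{K1999} S. V. Kislyakov, \emph{Interpolation of $H^p$-spaces: some recent developments}, Israel Math. Conf. Proc. \textbf{13} (1999), 102--140.

\bibitem{KX1997} S. V. Kislyakov and Q. Xu, \emph{Real interpolation and singular integrals}, St. Petersburg Math. J. \textbf{8} (1997), 593--615.

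\bibitem{P1992} G. Pisier, \emph{Interpolation between $H^p$ spaces and non-commutative generalizations I}, Pacific J. Math. \textbf{155} (1992), 341--368.

\bibitem{R1980} W. Rudin, \emph{Function theory in the unit ball of $\mathbb{C}^n$}, Springer, New York, 1980.

\bibitem{S2022} S. Schiffer, \emph{$L^\infty$-truncation of closed differential forms}, Calc. Var. Partial Differential Equations \textbf{61} (2022).

\bibitem{SW2021} C. B. Stockdale and N. A. Wagner, \emph{Weighted theory of Toeplitz operators on the Bergman space}, arXiv preprint, 2021.

\bibitem{V1977} N. Th. Varopoulos, \emph{BMO functions and the $\overline\partial$-equation}, Pacific J. Math. \textbf{71} (1977), 221--273.

\bibitem{Zh1992} K. Zhang, \emph{A construction of quasiconvex functions with linear growth at infinity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{19} (1992), 313--326.

\bibitem{Z2005} K. Zhu, \emph{Spaces of holomorphic functions in the unit ball}, Springer, New York, 2005.

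\end{thebibliography}

\end{document}
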